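\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\oD}{\overline D}

\begin{document}

\title{Markov inequalities on arbitrary compact sets of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize geometrically the compact sets of the plane on which Markov's inequality holds with a power of the degree, and also the points at which it holds locally. No interval, cone or regularity condition is assumed. The main step is a two-sided estimate, with absolute constants, for the logarithm of Green's function of an arbitrary compact set in terms of a length built from local capacities. We also determine the $n$-th Markov factor of every compact set, up to absolute constant factors in the value and in the degree.
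\end{abstract}

\section{Results}

For a non-empty compact set $K\subset\bC$ and $a\in K$, the local and global Markov factors are
\[
M_n(K,a)=\sup\{|P'(a)| : \deg P\le n,\ \|P\|_K\le1\},\qquad M_n(K)=\sup_{a\in K}M_n(K,a),
\]
where $\|\cdot\|_K$ is the supremum norm. The classical inequality of A.~A.~Markov says that $M_n([-1,1])=n^2$. Totik \cite{T01} found the asymptotic behaviour of these factors for finite unions of intervals. Kalmykov, Nagy and Totik \cite{KNT} treated every $K\subset\bR$ that has an interval on one side of $a$ and a gap on the other. In that case $M_n(K,a)/n^2$ tends to $2\pi^2\lim_{t\to a}\omega_K(t)^2|t-a|$, where $\omega_K$ is the equilibrium density. For smooth arcs and curves see the survey \cite{survey}.

Without such assumptions even the order of growth is in question. We call $K$ a \emph{Markov set} if its Markov exponent
\[
\mu(K)=\limsup_{n\to\infty}\frac{\log M_n(K)}{\log n}
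\]
is finite. Which sets are Markov sets? At which points does $M_n(K,a)$ grow at most like a power of $n$? How large is $M_n(K)$ in general? We answer these three questions for all compact sets of the plane.

For potential theory we refer to \cite{Ransford}. Let $\cp K$ be the logarithmic capacity of $K$, and $\Omega$ the unbounded component of $\bC\setminus K$. If $\cp K>0$, let $\nu_K$ be the equilibrium measure and
\begin{equation}\label{green}
g_K(z)=\int\log|z-t|\,d\nu_K(t)-\log\cp K
\end{equation}
Green's function with pole at infinity. We write $D(z,r)$ and $\oD(z,r)$ for open and closed discs, and $K_\delta=\{z:\dist(z,K)\le\delta\}$. The letters $c,C$ denote positive absolute constants, which may change from line to line.

Non-degenerate continua are Markov sets \cite{Pom}, and the Markov sets in a class of Cantor sets were identified in \cite{T95}. Recently Bia{\l}as-Cie\.z and Pierzcha{\l}a \cite{BP} proved that $K$ is a Markov set exactly when $g_K$ is H\"older continuous, and that the exponents are reciprocal (for exponent $1$ see \cite{TT}). This leaves the problem of recognizing H\"older continuity from the set. Carleson and Totik \cite{CT} gave a sufficient condition of Wiener type, which is also necessary under additional hypotheses such as a cone condition, but not in general. The local problem is different again: $M_n(K,a)$ can grow polynomially on a countable set (cf.\ \cite{EKS}), and such a set has no Green's function.

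After a linear change of variable we may assume $K\subset D(0,1)$. Set
\[
\gamma_K(z,r)=\left(\log\frac{er}{\cp(K\cap\oD(z,r))}\right)^{-1}\in[0,1],\qquad
w_K(z)=\int_0^\infty\gamma_K(z,r)\,\frac{dr}{r^2}.
\]
Here $\gamma_K$ is the usual term in Wiener's criterion, and $w_K(z)\le1/\dist(z,K)$. We use $w_K$ as the density of a metric, and put
\[
\ell_K(z)=\inf_J\int_Jw_K(t)\,|dt|,
\]
where $J$ runs through the rectifiable curves in $\bC\setminus K$ from $z$ to $\{|t|\ge2\}$. If there is no such curve, that is, if $z\notin\Omega$, then $\ell_K(z)=\infty$.

\begin{Th}\label{thset}
A non-empty compact set $K\subset D(0,1)$ is a Markov set if and only if
\[
\lambda(K):=\liminf_{\dist(z,K)\to0+}\ \frac{\ell_K(z)}{\log(1/\dist(z,K))}>0 .
\]
Moreover, $c/\lambda(K)\le\mu(K)\le C/\lambda(K)$.
\end{Th}

This comes from the following estimate, in which nothing is assumed about the shape or the regularity of the set.

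\begin{Th}\label{thgreen}
Let $K\subset D(0,1)$ be a compact set of positive capacity, and let $A=\log(2/\cp K)$. Then for all $z\in\Omega$ with $|z|\le2$
\begin{equation}\label{main}
c\,\ell_K(z)-C\le\log\frac{A}{g_K(z)}\le C\,\ell_K(z)+C .
\end{equation}
\end{Th}

In particular, $g_K(z)=O(|z-a|^\alpha)$ holds at $a\in\partial\Omega$ with some $\alpha>0$ if and only if $\liminf_{z\to a}\ell_K(z)/\log(1/|z-a|)>0$. This settles the problem treated in \cite{CT} for all plane sets. For $K\subset\bR$ the condition reduces to
\begin{equation}\label{wiener}
\liminf_{\delta\to0}\frac1{\log(1/\delta)}\int_\delta^1\gamma_K(a,r)\frac{dr}r>0
\end{equation}
(see Lemma \ref{lemreal}), which is a form of the Carleson--Totik criterion. In general $\ell_K$ also records the narrow passages on the way from $a$ to infinity. For example, let $K$ consist of $0$ and the circles $|z|=2^{-k^2}$, $k\ge1$, with an arc of angle $e^{-k}$ removed from the $k$-th circle. Then (\ref{wiener}) fails at $0$. But passing the $k$-th opening adds at least $ck$ to the length, so $g_K$ is H\"older continuous at $0$.

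For the local inequality $K$ has to be replaced by an exponentially small neighbourhood of it.

\begin{Th}\label{thlocal}
Let $K\subset D(0,1)$ be compact and $a\in K$. Then $M_n(K,a)=O(n^m)$ for some $m$ if and only if there is an $\varepsilon>0$ such that for all sufficiently small $\delta$, with $\eta=\exp(-\delta^{-\varepsilon})$,
\begin{equation}\label{loc}
\ell_{K_\eta}(z)\ge\varepsilon\log(1/\delta),\qquad z\in\oD(a,\delta).
\end{equation}
If $K\subset\bR$, then (\ref{loc}) can be replaced by
\begin{equation}\label{locreal}
\int_\delta^1\gamma_{K_\eta}(a,r)\frac{dr}r\ge\varepsilon\log(1/\delta).
\end{equation}
\end{Th}

Thus (\ref{locreal}) is the exact substitute for the interval condition of \cite{KNT} when any power of $n$ is allowed. It holds, for instance, for $K=\{0,1/2,1/3,\ldots\}$ at $0$. Indeed, for $\delta\le r\le\delta^\varepsilon$ spread a unit mass evenly over the circles of radius $\eta$ about the points of $K\cap[r/2,r]$. Its energy is at most $\log(C/r)$, so $\gamma_{K_\eta}(0,2r)\ge c$.

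A bi-Lipschitz homeomorphism of the plane changes distances, lengths and capacities by bounded factors. Hence, by Theorems \ref{thset} and \ref{thlocal}, such maps preserve both the global and the local Markov property.

We turn to the size of the factors. For $\delta>0$ let
\[
\kappa(\delta)=\delta\sup_{z\notin K_\delta}|\nabla g_{K_\delta}(z)| .
\]
If $\partial K_\delta$ is smooth, this is $2\pi\delta$ times the maximum of the equilibrium density of $K_\delta$. We shall see that $\kappa$ is non-decreasing and at most $1$. Let $\delta_K(t)=\sup\{\delta>0:\kappa(\delta)\le t\}$ be its inverse function, with $\sup\emptyset=0$.

\begin{Th}\label{thfactor}
For every non-empty compact set $K\subset\bC$ and every $n\ge1$
\begin{equation}\label{factor}
\frac1{5\,\delta_K(3/n)}\le M_n(K)\le\frac3{\delta_K(1/(2n))}.
\end{equation}
More precisely, for every $\delta>0$:
\begin{itemize}
\item[\rm(a)] if $n\kappa(\delta)<1$, then $\displaystyle M_n(K)\le\frac{1+n\kappa(\delta)}{1-n\kappa(\delta)}\cdot\frac1\delta$;
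\item[\rm(b)] if $(n+2)\kappa(\delta)\ge2+\tau$ with $0<\tau\le1$, then $\displaystyle M_n(K)\ge\frac{\tau^2}{5\delta}$.
\end{itemize}
The thresholds $1$ in {\rm(a)} and $2$ in {\rm(b)} cannot be improved.
\end{Th}

This covers irregular and polar sets, and all rates of growth. Part (b) is a refinement of the key planar estimate of \cite{BP}, and we prove it by their method. The new half is the matching bound (a).

Finally, on a Markov set the local factors are determined up to logarithms by the distances $\rho(a,t)=\dist(a,\{g_K\ge t\})$. The upper bound below is classical.

\begin{Th}\label{thpoint}
If $K$ is a Markov set, then there is a $B=B(K)$ such that for all $a\in K$ and $n\ge2$
\[
\frac1{B(\log n)\,\rho(a,B(\log n)/n)}\le M_n(K,a)\le\frac e{\rho(a,1/n)}.
\]
Hence $\limsup_n\log M_n(K,a)/\log n$ is the reciprocal of the H\"older exponent of $g_K$ at $a$.
\end{Th}

Theorem \ref{thgreen} rests on two facts about the same density: $|\nabla g_K|\le Cw_Kg_K$, and $w_K^2$ is a Hardy weight in $\bC\setminus K$. Harnack inequalities across sets of small capacity were studied by Aikawa \cite{Aikawa}. For uniformly thick sets, where $w_K$ is comparable with $1/\dist(\cdot,K)$ near $K$, Hardy's inequality is due to Ancona \cite{Ancona}. Hardy inequalities with a capacitary distance appear among Maz'ya's problems \cite{Mazya2}, and integrals similar to $w_K$ occur in the study of Bergman kernels \cite{PZ}. Our proof uses Maz'ya's capacitary Poincar\'e inequality \cite{Mazya} and an absorption device of Wannebo \cite{Wannebo}, with the Wiener integral in place of the logarithm of the distance. The passage from a Hardy inequality to exponential decay is Agmon's method \cite{Agmon}.

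\section{Properties of $w_K$}

In this section and the next one $\cp K>0$, and we usually drop the index $K$. The abbreviation q.e.\ means ``outside a polar set''. Integrals with no measure indicated are taken with respect to area.

If $\oD(z,r)\subset\oD(z',r')$, then $1/\gamma(z',r')\le1/\gamma(z,r)+\log(r'/r)$. Since $\gamma\le1$ and $1+\log x\le x$, it follows that
\begin{equation}\label{mon}
r\gamma(z,r)\le r'\gamma(z',r').
\end{equation}
Also, $\gamma$ is upper semicontinuous, because capacity is continuous along decreasing sequences of compact sets. Put
\[
S(z,r)=\int_r^\infty\gamma(z,s)\frac{ds}{s^2},
\]
so that $w(z)=S(z,r)$ for $0\le r\le\dist(z,K)$. By (\ref{mon}),
\begin{equation}\label{S1}
\gamma(z,r)/2\le rS(z,r)\le1 .
\end{equation}
If $|z-z'|\le(k-1)r$, then $\oD(z',s)\subset\oD(z,ks)$ for $s\ge r$, so (\ref{mon}) gives
\begin{equation}\label{S2}
S(z',r)\le k^2S(z,kr)\le k^2S(z,r).
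\end{equation}
Letting $k\to1$ we see that $w$ is continuous on $\bC\setminus K$. Integration by parts gives
\begin{equation}\label{S3}
\left|\int_\delta^RS(z,r)\,dr-\int_\delta^R\gamma(z,r)\frac{dr}r\right|\le1,\qquad0\le\delta<R.
\end{equation}

\begin{Lem}\label{lemreal}
Let $K\subset D(0,1)$ lie in the strip $|\Im z|\le\delta/2$, where $0<\delta<1$. Let $a\in(-1,1)$ and $W=\int_\delta^1\gamma(a,r)\,dr/r$. Then
\[
(W-1)/4\le\inf_{\oD(a,\delta)}\ell\le9(W+2).
\]
\end{Lem}
\begin{proof}
If $|t-a|=y$, then $w(t)\ge S(a,y)/4$ by (\ref{S2}). Along any admissible curve $y$ takes all values in $[\delta,1]$, so (\ref{S3}) gives the first inequality. For the second use the vertical ray from $a+i\delta$, on which $w(a+iy)=S(a+iy,y/2)\le9S(a,y)$.
\end{proof}

Next we introduce the renormalized Wiener integral
\[
\psi(z,r)=\int_r^R\gamma(z,s)\frac{ds}s-\log\log\frac{eR}{\cp K},
\]
where $R$ is so large that $K\subset\oD(z,R)$. It does not depend on $R$, and it decreases to $-\infty$ as $r\to\infty$. For $z\notin K$ we write $\psi(z)=\psi(z,0)$.

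\begin{Lem}\label{lempsi}
If $|z-z'|\le r$, then $|\psi(z',r)-\psi(z,r)|\le8$. The function $\psi(z)$ is locally Lipschitz in $\bC\setminus K$, and $|\nabla\psi|\le8w$ almost everywhere there.
\end{Lem}
\begin{proof}
Let $h=|z-z'|\le r$. By (\ref{mon}), $s\gamma(z',s)\le(s+h)\gamma(z,s+h)$. Substituting $t=s+h$ and letting $R\to\infty$ we get
\[
\psi(z',r)-\psi(z,r)\le\int_{r+h}^\infty t\gamma(z,t)\left(\frac1{(t-h)^2}-\frac1{t^2}\right)dt\le8hS(z,r),
\]
since $t\ge2h$ in the integral. The first claim follows from (\ref{S1}) and symmetry. For the second take $r<\dist(z,K)/2$ and use the continuity of $w$.
\end{proof}

The following potential will be used twice. Suppose that $F=K\cap\oD(0,1)$ is not polar, and let $\gamma=\gamma(0,1)$. Let
\[
G(z,t)=\log\frac{|4-z\bar t|}{2|z-t|},\qquad q(z)=\int G(z,t)\,d\nu_F(t)
\]
be the Green kernel of $D(0,2)$ and the Green potential of $\nu_F$. For $|t|\le1$ the quantity $|4-z\bar t|/2$ is at most $3$ in $D(0,2)$ and at least $3/2$ in $\oD(0,1)$. Hence, by Frostman's theorem,
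\begin{equation}\label{q}
q\le2/\gamma\ \text{ in }D(0,2),\qquad q\ge1/(3\gamma)\ \text{ q.e.\ on }F.
\end{equation}

The next lemma is Maz'ya's inequality in the form we need.

\begin{Lem}\label{lempoin}
If $f$ is a real Lipschitz function on $\bC$ that vanishes on $K$, then
\begin{equation}\label{poin}
\frac{\gamma(z,r)}{r^2}\int_{D(z,r)}f^2\le C\int_{D(z,r)}|\nabla f|^2 .
\end{equation}
Here $r^{-2}\int_{D(z,r)}f^2$ can be replaced by the mean of $f^2$ over any circle $|t-z|=s$ with $r/16\le s\le r$.
\end{Lem}
\begin{proof}
We may assume $z=0$, $r=1$ and $\gamma=\gamma(0,1)>0$. Let $b$ be the mean of $f$ on $D(0,1)$, and $E=\int_{D(0,1)}|\nabla f|^2$. By Poincar\'e's inequality, reflection and a cut-off, $f-b$ extends from $\oD(0,1)$ to a Lipschitz function $f_1$ with compact support in $D(0,2)$ and $\int|\nabla f_1|^2\le CE$. Since $f_1=-b$ on $F$,
\[
2\pi|b|=\left|\int\nabla f_1\cdot\nabla q\right|,\qquad\text{while}\qquad\int_{D(0,2)}|\nabla q|^2=2\pi\int q\,d\nu_F\le\frac{4\pi}\gamma .
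\]
So $\gamma b^2\le CE$. The means of $(f-b)^2$ over the disc and over the circles are at most $CE$ by the Poincar\'e and trace inequalities.
\end{proof}

\begin{Prop}\label{prophardy}
There is an absolute constant $C_0$ such that
\[
\int w^2f^2\le C_0\int|\nabla f|^2
\]
for all real Lipschitz functions $f$ with compact support in $\bC\setminus K$.
\end{Prop}
\begin{proof}
Let $0<\beta\le1/2$. Multiply (\ref{poin}) for the disc $D(y,r)$ by $r^{-2}S(y,r)e^{\beta\psi(y,r)}$, and integrate over all $y\in\bC$ and $r>0$. By (\ref{mon}), (\ref{S2}) and Lemma \ref{lempsi}, for $|y-z|\le r/2$ we have
\[
\gamma(y,r)\ge\tfrac12\gamma(z,r/2),\quad S(y,r)\ge\tfrac14S(z,r/2),\quad\psi(y,r)\ge\psi(z,r/2)-9,
\]
and for $|y-z|\le r$ we have $S(y,r)\le4S(z,r)$ and $\psi(y,r)\le\psi(z,r)+8$. Therefore Fubini's theorem gives $\int f^2X\le C\int|\nabla f|^2Y$, where
\[
X(z)=\int_0^\infty\frac{\gamma(z,r)}{r^2}S(z,r)e^{\beta\psi(z,r)}dr,\qquad
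Y(z)=\int_0^\infty S(z,r)e^{\beta\psi(z,r)}dr .
\]

Fix $z\notin K$ and put $r_0=2/w(z)$. Then $S(z,r_0)\le w(z)/2$ by (\ref{S1}), and $\psi(z)-\psi(z,r)\le rw(z)\le2$ for $r\le r_0$. As $\partial S/\partial r=-\gamma/r^2$,
\[
X(z)\ge e^{\beta\psi(z)-1}\,\frac{S(z,0)^2-S(z,r_0)^2}2\ge c\,w(z)^2e^{\beta\psi(z)} .
\]
For $r\le s$ we have $\psi(z,r)\le\psi(z,s)+\log(s/r)$, so
\begin{align*}
Y(z)&=\int_0^\infty\frac{\gamma(z,s)}{s^2}\int_0^se^{\beta\psi(z,r)}dr\,ds\\
&\le2\int_0^\infty\frac{\gamma(z,s)}se^{\beta\psi(z,s)}ds=\frac2\beta e^{\beta\psi(z)} .
\end{align*}
Thus, with an absolute constant $C_1$,
\[
\int w^2f^2e^{\beta\psi}\le\frac{C_1}\beta\int|\nabla f|^2e^{\beta\psi}.
\]
Apply this to $fe^{-\beta\psi/2}$ in place of $f$. By Lemma \ref{lempsi},
\[
\int w^2f^2\le\frac{2C_1}\beta\int|\nabla f|^2+32C_1\beta\int w^2f^2 .
\]
All these integrals are finite, and it remains to choose $\beta$ with $32C_1\beta\le1/2$.
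\end{proof}

\section{Proof of Theorem \ref{thgreen}}

The function $g=g_K$ is non-negative and subharmonic in $\bC$, harmonic off $K$, and zero q.e.\ outside $\Omega$. Let $\bar g(z,r)$ be its mean over $|t-z|=r$, and let $\nu=\nu_K$. By (\ref{green}),
\begin{equation}\label{mean}
\bar g(z,r)=g(z)+\int_0^r\nu(\oD(z,s))\frac{ds}s,\qquad\bar g(z,r)\ge\log\frac r{\cp K}.
\end{equation}

\begin{Lem}\label{lemmass}
For all $z\in\bC$ and $r>0$
\begin{equation}\label{mass}
c\,\nu(\oD(z,r))\le\gamma(z,r)\,\bar g(z,2r)\le C\,\nu(\oD(z,2r)).
\end{equation}
\end{Lem}
\begin{proof}
Let $z=0$, $r=1$ and $F=K\cap\oD(0,1)$. Equilibrium measures do not charge polar sets, so we may assume that $F$ is not polar. In $D(0,2)$ write $g=h-p$, where $h\ge0$ is harmonic, $h(0)=\bar g(0,2)$, and $p$ is the Green potential of $\nu|_{D(0,2)}$. Since $p=h$ q.e.\ on $F$,
\[
\int h\,d\nu_F=\int p\,d\nu_F=\int_{D(0,2)}q\,d\nu .
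\]
By Harnack's inequality the left side lies between $h(0)/3$ and $3h(0)$. On the right side use (\ref{q}).
\end{proof}

\begin{Lem}\label{lemdouble}
If $\gamma(z,4r)\le1/40$, then $\bar g(z,2r)\le16\,\bar g(z,r)$.
\end{Lem}
\begin{proof}
Let $z=0$, $4r=1$, $F=K\cap\oD(0,1)$ and $\gamma=\gamma(0,1)$. Put
\[
v(t)=\gamma\int\log\frac e{|t-x|}\,d\nu_F(x),
\]
with $v=0$ if $F$ is polar. Then $v$ is lower semicontinuous, $0\le v\le1$ on $\oD(0,1)$, and $v=1$ q.e.\ on $F$. Its mean over $|t|=1/4$ is at most $\gamma\log(4e)<1/16$.

Let $z_0\in\Omega$, $|z_0|=1/2$ and $0<b<g(z_0)$. By the extended maximum principle, the component of $\{t\in\Omega:g(t)>b\}$ containing $z_0$ is unbounded. So it contains a simple polygonal arc $J$ from $z_0$ to the unit circle, lying in $D(0,1)$ except for its endpoint. Let $\varphi$ be the harmonic measure of $J$ in $D(0,1)\setminus J$, with $\varphi=1$ on $J$. The points of $|t|=1/4$ have pseudo-hyperbolic distance at most $2/3$ from $z_0$. Hence the Beurling--Nevanlinna projection theorem \cite[Sec.\ 4.5]{Ransford} gives
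\[
\varphi(t)\ge\frac2\pi\arcsin\frac{1-2/3}{1+2/3}>\frac18,\qquad|t|=\frac14 .
\]
The function $g+bv-b\varphi$ is bounded and harmonic in $D(0,1)\setminus(K\cup J)$, and has non-negative lower limit at q.e.\ boundary point. So it is non-negative in that set. It is also non-negative on $J$ and q.e.\ on $F$. Averaging over $|t|=1/4$ gives $\bar g(0,1/4)\ge b/16$. Thus $g\le16\,\bar g(0,1/4)$ q.e.\ on $|t|=1/2$.
\end{proof}

\begin{Prop}\label{propgrad}
In $\Omega$ we have $|\nabla g|\le Cwg$.
\end{Prop}
\begin{proof}
Fix $z\in\Omega$ and let $R=1/(320w(z))$. For $r\le R$ we have $\gamma(z,4r)\le8rw(z)\le1/40$ by (\ref{S1}). So the two preceding lemmas give
\[
\nu(\oD(z,r))\le C\gamma(z,r)\,\bar g(z,r),\qquad r\le R.
\]
By (\ref{mean}) it follows that
\[
\log\frac{\bar g(z,R)}{g(z)}\le C\int_0^R\gamma(z,r)\frac{dr}r\le CRw(z)\le C .
\]
Hence $\bar g(z,R)\le Cg(z)$, and $\nu(\oD(z,r))\le C\gamma(z,r)g(z)$ for $r\le R$. Differentiating the Poisson--Jensen formula for $D(z,R)$ at the centre, we obtain
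\begin{align*}
|\nabla g(z)|&\le\frac{2\bar g(z,R)}R+\int_{D(z,R)}\frac{d\nu(t)}{|t-z|}\\
&\le\frac{2\bar g(z,R)+\nu(\oD(z,R))}R+\int_0^R\nu(\oD(z,r))\frac{dr}{r^2}\le Cw(z)g(z).\qedhere
\end{align*}
\end{proof}

The last lemma will turn an integral estimate into a pointwise one. By the $w$-length of a curve $J$ we mean $\int_Jw_K\,|dt|$.

\begin{Lem}\label{lempath}
There is an absolute constant $\gamma_0>0$ with the following property. Suppose that $z\notin K$ and $\gamma(z,r)\le\gamma_0$ for $0<r<R$. Then there is a circle $\Sigma$ with centre $z$ and radius in $[R/16,R/8]$, each point of which can be joined to $z$ in $\bC\setminus K$ by a rectifiable curve of $w$-length at most
\[
C+C\int_0^R\gamma(z,r)\frac{dr}r .
\]
\end{Lem}
\begin{proof}
Let $z=0$ and $0<r\le R/16$. We claim that there are a circle $|t|=s$ with $r<s<2r$ and a segment $[re^{i\theta},4re^{i\theta}]$ that miss $K$ and have $w$-length at most $CrS(0,r)$.

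Put $F=K\cap\oD(0,8r)$ and $\gamma=\gamma(0,8r)\le\gamma_0$. By (\ref{S2}),
\begin{equation}\label{split}
w_K(t)\le w_F(t)+S(t,r)\le w_F(t)+25S(0,r),\qquad r\le|t|\le4r.
\end{equation}
A polar set has zero linear measure, so almost all of the circles and segments miss it. This proves the claim if $F$ is polar, for then $w_F=0$. Otherwise let
\[
I(t)=\int\frac{d\nu_F(x)}{|t-x|},\qquad U(t)=\int\log\frac{8er}{|t-x|}\,d\nu_F(x),
\]
so that $g_F=1/\gamma-U$. Lemma \ref{lemmass} for the set $F$ gives $\gamma_F(t,u)g_F(t)\le C\nu_F(\oD(t,2u))$ for all $u>0$. Integrating against $du/u^2$ we get
\begin{equation}\label{wF}
w_F(t)g_F(t)\le CI(t).
\end{equation}

On the circle $|t-x|\ge\bigl|s-|x|\bigr|$, and on the segment $|t-x|\ge r|\sin(\theta-\arg x)|$. Inserting these bounds, we majorize $U$ on the two curves by non-negative functions of $s$ and of $\theta$ whose averages are at most $C$. The averages of $\int I\,|dt|$ over the circles and over the segments are also at most $C$, because $\int_{D(0,4r)}I\le Cr$. Hence, with an absolute constant $C_2$, there are sets of $s$ and of $\theta$ of positive measure for which $U\le C_2$ on the curve and $\int I\,|dt|\le C_2$.

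Set $\gamma_0=1/(2C_2)$. Then $g_F\ge1/(2\gamma)$ on these curves. We choose them to miss the polar set $F\cap\{g_F>0\}$, and then they miss $K$. By (\ref{split}), (\ref{wF}) and (\ref{S1}), their $w$-length is at most $C\gamma+CrS(0,r)\le CrS(0,r)$. This proves the claim.

Apply the claim with $r_k=2^{-k}R/16$, $k\ge0$, and let $\Sigma$ be the circle for $k=0$. The $(k+1)$-st segment meets the $k$-th and the $(k+1)$-st circle. So each point of $\Sigma$ is joined to $0$ by a curve of $w$-length at most
\[
C\sum_kr_kS(0,r_k)\le C\int_0^RS(0,r)\,dr,
\]
and (\ref{S3}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thgreen}]
From (\ref{green}) and $g(t)\ge\log|t|$ we have
\begin{equation}\label{outer}
g\ge A/2\ \text{ on }|t|=2,\qquad g\le2A\ \text{ on }\oD(0,2),\qquad g\le3A\ \text{ on }\oD(0,4).
\end{equation}
Integrating Proposition \ref{propgrad} along curves gives the right inequality in (\ref{main}).

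For the left one, note that $\ell$ is locally Lipschitz in $\Omega$, that $|\nabla\ell|\le w$, and that $\ell(t)=0$ for $|t|\ge2$. Let $b=(2C_0)^{-1/2}$, and for $\delta>0$ put
\[
u=\max(g_{K_\delta}-\delta,0),\qquad\chi(t)=e^{b\ell(t)}\min\bigl(1,\max(3-|t|,0)\bigr).
\]
The set $K_\delta$ is regular, being a union of closed discs. So $u$ is subharmonic, its support lies in $\Omega$, and $g_{K_\delta}$ is harmonic near this support. Also $u\le g$, and $u\to g$ in $\Omega$ as $\delta\to0$. The function $f=\chi u$, extended by zero, is Lipschitz with compact support in $\Omega$. By harmonicity $\int\nabla u\cdot\nabla(\chi^2u)=0$, and therefore
\[
\int|\nabla f|^2=\int u^2|\nabla\chi|^2\le b^2\int w^2f^2+\int_{2<|t|<3}u^2 .
\]
By Proposition \ref{prophardy} the first term on the right is at most half of the left side. Thus
\begin{equation}\label{energy}
\int|\nabla f|^2\le CA^2 .
\end{equation}

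Now fix $z\in\Omega$ with $|z|\le2$, and put
\[
W=\int_0^1\gamma(z,r)\frac{dr}r,\qquad R=\min\bigl(1,\ \inf\{r>0:\gamma(z,r)>\gamma_0\}\bigr).
\]
Let $\Sigma$ be the circle from Lemma \ref{lempath}. The mean of $f$ over $\Sigma$ is at most $CA$. Indeed, if $R<1$, then $\gamma(z,R)\ge\gamma_0$ by semicontinuity, and we apply (\ref{energy}) and Lemma \ref{lempoin}. If $R=1$, we apply (\ref{energy}) and the Poincar\'e and trace inequalities for functions supported in $\oD(0,3)$.

On the other hand, on $\Sigma$ we have $|t|\le5/2$ and $\ell(t)\ge\ell(z)-C(1+W)$, and the mean of $u$ over $\Sigma$ is at least $u(z)$. Letting $\delta\to0$ we obtain
\[
b\,\ell(z)\le\log\frac A{g(z)}+C(1+W).
\]
Finally, (\ref{mass}), (\ref{mean}) and (\ref{outer}) give the classical Wiener-type estimate
\[
W\le C\int_0^1\frac{\nu(\oD(z,2r))}{\bar g(z,2r)}\frac{dr}r=C\log\frac{\bar g(z,2)}{g(z)}\le C\log\frac{3A}{g(z)},
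\]
and the left inequality in (\ref{main}) follows.
\end{proof}

\section{Proof of Theorems \ref{thset} and \ref{thfactor}}

Let $H_\delta(r)=\max_{K_r}g_{K_\delta}$. This is the supremum over $a\in K$ of the maxima of a subharmonic function on $\oD(a,r)$, so it is convex in $\log r$ (cf.\ \cite{BB}). Also $0\le H_\delta(r)\le\log(r/\delta)$ for $r\ge\delta$.

By the maximum principle $g_{K_\delta}(z+h)\le g_{K_\delta}(z)+H_\delta(\delta+|h|)$; this is B{\l}ocki's translation argument, see \cite{BB}. Conversely, $H_\delta(r)\le(r-\delta)\sup|\nabla g_{K_\delta}|$. Hence $\kappa(\delta)$ is the right derivative of $H_\delta$ with respect to $\log r$ at $r=\delta$, and $\kappa\le1$.

For $s>\delta$ the maximum principle gives $g_{K_\delta}\le g_{K_s}+H_\delta(s)$, so the right derivative of $H_\delta$ with respect to $\log r$ at $r=s$ is at most $\kappa(s)$. By convexity, $\kappa$ is non-decreasing and
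\begin{equation}\label{H}
\kappa(\delta)\log\frac r\delta\le H_\delta(r)\le\int_\delta^r\kappa(s)\frac{ds}s,\qquad r\ge\delta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thfactor}(a)]
Let $P$ be non-constant of degree at most $n$, with $\|P\|_{K_\delta}=1$. There are $a\in K$ and $z_0$ with $|z_0-a|=\delta$ and $|P(z_0)|=1$. The function $f(\zeta)=P(a+\zeta(z_0-a))$ maps the unit disc into itself. By the Schwarz--Pick and Bernstein--Walsh lemmas,
\[
|f(x)|\le\frac{x+|f(0)|}{1+x|f(0)|}\quad(0<x<1),\qquad|f(x)|\le e^{nH_\delta(x\delta)}\quad(x>1).
\]
Both become equalities at $x=1$, where $|f|$ is differentiable. Comparing derivatives there, we find
\[
\frac{1-|f(0)|}{1+|f(0)|}\le n\kappa(\delta),\qquad\text{so}\qquad\|P\|_K\ge|f(0)|\ge\frac{1-n\kappa(\delta)}{1+n\kappa(\delta)}.
\]
Since $\|P'\|_K\le1/\delta$ by Cauchy's inequality, (a) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thfactor}(b)]
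We may assume $\delta=1$ and $M=M_n(K)<\infty$. Let $r>1$, let $\xi\in K_r$ lie in the unbounded component of $\bC\setminus K_1$, and choose $a\in K$ with $|\xi-a|\le r$. By Taylor's formula $|P(\xi)|\le e^{rM}\|P\|_K$ for $\deg P\le n$. By the Hahn--Banach theorem there is a complex measure $\sigma$ on $K$ with $\|\sigma\|\le e^{rM}$ and $P(\xi)=\int P\,d\sigma$ for these $P$. Following \cite{BP}, put
\[
h(t)=\frac{\xi-a}{t-a}\int\frac{\xi-x}{t-x}\,d\sigma(x).
\]
Then $h(\xi)=1$. Since $\int(\xi-x)x^j\,d\sigma(x)=0$ for $0\le j<n$, we have $h(t)=O(|t|^{-n-2})$ at infinity. From $|\xi-x|\le r+|t-a|+|t-x|$ we get $|h|\le r(r+2)e^{rM}$ on $\partial K_1$.

Apply the maximum principle to $\log|h|+(n+2)g_{K_1}$ at $\xi$, and take the supremum over $\xi$. With (\ref{H}) this gives
\[
(2+\tau)\log r\le(n+2)H_1(r)\le rM+2\log r+2/r .
\]
For $r=4/\tau$ we obtain $rM\ge\tau(\log4-1/2)$, so $M\ge\tau^2/5$.
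\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thfactor}]
The estimate (\ref{factor}) follows from (a) with $n\kappa(\delta)\le1/2$ and from (b) with $\tau=1$. It remains to discuss the thresholds.

If $K$ has $n$ points, then $M_n(K)=\infty$. Equal masses on the $n$ circles of $\partial K_\delta$ give $\log(1/\cp K_\delta)\le n^{-1}\log(1/\delta)+O(1)$ as $\delta\to0$. By (\ref{green}) the same bound holds for $H_\delta(1)$, so $n\kappa(\delta)\le1+o(1)$ by (\ref{H}). Thus the threshold $1$ cannot be raised.

Next let $n=2N$, $0<\theta<1$ and $K=\{0\}\cup\{j,\,j+\delta^\theta:1\le j\le N\}$, and let $\delta\to0$. Lagrange interpolation gives $M_n(K)=O(\delta^{-\theta})=o(1/\delta)$. Let $m_0,m_j,m_j'$ be the masses of $\nu_{K_\delta}$ on the circles about $0$, $j$, $j+\delta^\theta$. The equilibrium potential has the same value at all these points, so
\[
m_0=m_j+\theta m_j'+o(1)=m_j'+\theta m_j+o(1).
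\]
Therefore $m_0\to(1+\theta)/(n+1+\theta)$. By (\ref{mean}) we have $H_\delta(r)\ge m_0\log(r/\delta)$, so $\kappa(\delta)\ge m_0$. Hence $(n+2)\kappa(\delta)\ge1+\theta$ for small $\delta$, and the threshold $2$ cannot be lowered.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thset}]
For completeness we first recover the planar theorem of \cite{BP}. Let $\mu(K)<m<\infty$. For small $\delta$ and $n=\lfloor(6\delta)^{-1/m}\rfloor$ we have $M_n(K)<1/(5\delta)$, so Theorem \ref{thfactor}(b) gives $\kappa(\delta)\le3(6\delta)^{1/m}$. By (\ref{H}), $H_\delta(r)=O(r^{1/m})$ uniformly for $0<\delta\le r\le1$. Since $\cp K_\delta\ge e^{-H_\delta(1)}$ by (\ref{mean}), letting $\delta\to0$ shows that $\cp K>0$ and $g_K(z)=O(\dist(z,K)^{1/m})$.

Conversely, suppose that $\cp K>0$ and $g_K(z)=O(\dist(z,K)^\alpha)$ in $\Omega$, with $\alpha>0$. The Bernstein--Walsh lemma and Cauchy's inequality on circles of radius $n^{-1/\alpha}$ give $\mu(K)\le1/\alpha$. Hence for non-polar $K$
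\[
\frac1{\mu(K)}=\liminf_{\dist(z,K)\to0,\ z\in\Omega}\ \frac{\log(1/g_K(z))}{\log(1/\dist(z,K))}.
\]
By Theorem \ref{thgreen} this lies between $c\lambda(K)$ and $C\lambda(K)$.

If $K$ is polar, then $\mu(K)=\infty$ by the first paragraph. Also $w_K=0$ and $\bC\setminus K$ is connected, so $\lambda(K)=0$.
\end{proof}

\section{Proof of Theorems \ref{thlocal} and \ref{thpoint}}

A Markov inequality at a single point cannot be iterated, so the use of Taylor's formula above is no longer possible. Instead we dualize the functional $P\mapsto P'(a)$ itself.

\begin{Lem}\label{lemlocal}
Let $K\subset D(0,1)$ be compact, $a\in K$, $0<\eta,\delta\le1$ and $\Lambda=\log(e/\eta)$. If $16\Lambda\delta M_n(K,a)\le1$, then $g_{K_\eta}\le2\Lambda/n$ on $\oD(a,\delta)$.
\end{Lem}
\begin{proof}
We may assume $\eta\le\delta$, for otherwise the disc lies in $K_\eta$. Translate $a$ to $0$, so that $K\subset D(0,2)$, and put $M=M_n(K,a)\le1/(16\eta)$. There is a complex measure $\sigma$ on $K$ with $\|\sigma\|\le M$ and $P'(0)=\int P\,d\sigma$ for $\deg P\le n$. Then
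\[
h(t)=1-t^2\int\frac{d\sigma(x)}{t-x}
\]
is $O(|t|^{-n})$ at infinity, and $|h|\le1+9M/\eta\le2/\eta^2$ on $\partial K_\eta$. Hence, in the unbounded component $V$ of $\bC\setminus K_\eta$,
\begin{equation}\label{dual}
ng_{K_\eta}+\log|h|\le\log(2/\eta^2).
\end{equation}
For each $x$ the average of $1/\max\bigl(\bigl|s-|x|\bigr|,\eta\bigr)$ over $\delta<s<2\delta$ is at most $2\Lambda/\delta$. So there is an $s\in(\delta,2\delta)$ such that for all $t\in V$ with $|t|=s$
\[
|h(t)-1|\le4\delta^2\cdot\frac{2\Lambda M}\delta\le\frac12 .
\]
By (\ref{dual}), $ng_{K_\eta}\le\log(4/\eta^2)\le2\Lambda$ at these points, while $g_{K_\eta}=0$ at the other points of the circle $|t|=s$. The maximum principle completes the proof.
\end{proof}

\begin{proof}[Proof of the necessity in Theorem \ref{thlocal}]
Choose $m\ge1$ with $M_n(K,a)\le n^m$ for large $n$, and put $\alpha=1/(5m)$. Let $0<\varepsilon\le\alpha$, $\eta=\exp(-\delta^{-\varepsilon})$ and $n=\lfloor\delta^{-1/(2m)}\rfloor$. For small $\delta$ we have $K_\eta\subset D(0,1)$, $\Lambda\le2\delta^{-\alpha}$ and
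\[
16\Lambda\delta M_n(K,a)\le32\delta^{1/2-\alpha}\le1 .
\]
By Lemma \ref{lemlocal}, $g_{K_\eta}\le2\Lambda/n\le\delta^\alpha$ on $\oD(a,\delta)$. Now apply Theorem \ref{thgreen} to $K_\eta$. Since $A\ge\log2$, we get $\ell_{K_\eta}\ge c\alpha\log(1/\delta)-C$ on this disc. This gives (\ref{loc}) for small $\delta$ if also $\varepsilon<c\alpha$.
\end{proof}

\begin{proof}[Proof of the sufficiency in Theorem \ref{thlocal}]
Let $\delta$ be small and $A=\log(2/\cp K_\eta)$. By (\ref{loc}) and Theorem \ref{thgreen}, $g_{K_\eta}\le CA\delta^{c\varepsilon}$ on $\oD(a,\delta)$. By (\ref{mean}), the mean of $g_{K_\eta}$ over the boundary of this disc is at least $A-\log(2/\delta)$. Fix $0<\alpha<\min(c,1)\varepsilon$. It follows that for small $\delta$
\[
A\le2\log(2/\delta),\qquad g_{K_\eta}\le\delta^\alpha\ \text{ on }\oD(a,\delta).
\]

For large $n$ take $\delta=n^{-1/\alpha}$. Let $\deg P\le n$ and $Q=\|P\|_{K_\eta}$. By (\ref{outer}) and the Bernstein--Walsh lemma, $|P|\le Qe^{2nA}$ on $\oD(0,2)$, so $|P'|\le Qe^{2nA}$ on the unit disc. Hence
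\[
Q\le\|P\|_K+\eta e^{2nA}Q,\qquad\text{where}\quad\eta e^{2nA}\le\exp\bigl(-\delta^{-\varepsilon}+4\delta^{-\alpha}\log(2/\delta)\bigr)\le\frac12 .
\]
Thus $Q\le2\|P\|_K$, and $|P|\le2e\|P\|_K$ on $\oD(a,\delta)$. Cauchy's inequality gives $M_n(K,a)\le2e\,n^{1/\alpha}$.

Finally, both (\ref{loc}) and (\ref{locreal}) become weaker as $\varepsilon$ decreases. So the statement about real sets follows from Lemma \ref{lemreal} applied to $K_\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thpoint}]
The upper bound follows from the Bernstein--Walsh lemma and Cauchy's inequality. For the lower one let $K\subset D(0,1)$, so that $M_n(K,a)\ge1$. By the proof of Theorem \ref{thset}, $g_K(z)=O(\dist(z,K)^\alpha)$ for some $\alpha>0$. With $\eta=n^{-1/\alpha}$ the maximum principle gives $g_K\le g_{K_\eta}+O(1/n)$.

Apply Lemma \ref{lemlocal} with this $\eta$ and $\delta=1/(16\Lambda M_n(K,a))$. Since $\Lambda=O(\log n)$, there is a $B=B(K)$ such that $16\Lambda\le B\log n$ and $g_K<B(\log n)/n$ on $\oD(a,\delta)$. Hence $\rho(a,B(\log n)/n)\ge\delta$, which gives the lower bound.
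\end{proof}

\end{document}
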